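\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\co}{co}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Lipschitz extensions, type and cotype]{Lipschitz extensions, type and cotype in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Banach space has type 2 whenever all Hilbert-valued Lipschitz maps defined on its subsets extend to the whole space. This solves the Lipschitz counterpart of the Maurey extension problem. We also prove that a superreflexive space has cotype 2 whenever all Lipschitz maps from subsets of Hilbert space into it extend. As a consequence, we characterize the pairs of infinite dimensional UMD spaces with the Lipschitz extension property.
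\end{abstract}

\maketitle

\section{Introduction}

This note deals with necessary conditions for the extension of Lipschitz maps between Banach spaces. A pair $(X,Y)$ has the Lipschitz extension property (LEP for short) if every Lipschitz map from a subset of $X$ into $Y$ extends to a Lipschitz map from $X$ into $Y$.

Maurey \cite{Mau74} proved that linear operators from subspaces of a space of type 2 into a space of cotype 2 always extend. Johnson and Lindenstrauss \cite{JL84} asked for a nonlinear analogue. By the work of Ball \cite{Bal92} and of Naor, Peres, Schramm and Sheffield \cite{NPSS06}, the pair $(X,Y)$ has the LEP when $X$ is 2-uniformly smooth and $Y$ is 2-uniformly convex. Recently the pairs $(\ell_2,L_1)$ and $(\ell_2,\ell_1)$ were added to the list \cite{Nao26,Ope26}.

We consider the converse question, namely whether type 2 and cotype 2 are necessary. Our main result (Theorem \ref{main}) answers it in the affirmative for all uniformly convex targets: if $X$ and $Y$ are infinite dimensional, $Y$ is superreflexive and $(X,Y)$ has the LEP, then $X$ has type 2 and $Y$ has cotype 2. No further assumption is made on $X$. Some assumption on $Y$ is needed, since $(X,\ell_\infty)$ always has the LEP. The theorem also covers H\"older maps, and for UMD spaces it gives a characterization (Corollary \ref{umd}).

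To our knowledge, the best general condition on the domain came from the linear theory. If $(X,\ell_2)$ has the LEP, then operators from subspaces of $X$ into $\ell_2$ extend linearly \cite{Lin64}. Hence $X$ has weak type 2 by a theorem of Milman and Pisier \cite{MP86}, and this is strictly weaker than type 2. The Maurey extension problem asks whether $X$ has type 2 when operators into all spaces of cotype 2 extend. Casazza and Nielsen \cite{CN03} solved it for spaces with the Gaussian average property, and in particular for Banach lattices. We solve its Lipschitz counterpart for all Banach spaces, with $\ell_2$ as the only target. Our maps are nonlinear, so we make no claim about the linear problem.

For the target there is no linear obstruction, because operators defined on subspaces of $\ell_2$ always extend. Naor \cite{Nao01} showed that $(\ell_2,L_q)$ fails the LEP for $2<q<\infty$. Our result also reaches spaces which have cotype $q$ for every $q>2$, and spaces without lattice structure.

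The proof has three steps. First, we attach to a Rademacher sum a H\"older map, whose constant does not depend on the sum. Next, we restrict this map to a net, where it is Lipschitz, and extend it. This gives a Lipschitz map close to the original one. Finally, we average the discrete derivatives of the new map and obtain a linear inequality. The last two steps follow a known pattern, see \cite{JL84}, \cite{Bou87}, \cite[Chapter 2]{BL00} and \cite{Nao01}. In $L_p$ spaces the first step is provided by the Mazur map, and the point of this note is to find a substitute in general spaces (Theorems \ref{source} and \ref{target}). We obtain it by a minimax argument, of the kind used by Naor \cite{Nao14,Nao21} to relate average distortion to nonlinear spectral gaps. The dual estimates combine Ball's resolvent method \cite{Bal92} with Pisier's theorem on the Rademacher projection \cite{Pis82}. The latter was also used to prove spectral gap estimates in \cite{MN14}.

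We now fix the terminology. All Banach spaces are real. Given $n\in\N$, we put $\Omega=\{-1,1\}^n$, and $\E$ denotes the uniform average over $\Omega$. For a map $f$ from $\Omega$ into a Banach space $Z$ we write $\|f\|_r=(\E\|f\|^r)^{1/r}$. For $x=(x_i)\in Z^n$ we write
$$S_x(\sigma)=\sum_{i=1}^n\sigma_ix_i\qquad(\sigma\in\Omega).$$

\begin{definition}
Let $1<p\le2\le q<\infty$. A Banach space $Z$ has type $p$, respectively cotype $q$, if there is $T>0$ such that for all $n\in\N$ and $x\in Z^n$,
$$\|S_x\|_2\le T\Big(\sum_i\|x_i\|^p\Big)^{1/p},\quad\text{respectively}\quad\Big(\sum_i\|x_i\|^q\Big)^{1/q}\le T\|S_x\|_2.$$
It has nontrivial type if it has type $p$ for some $p>1$.
\end{definition}

\begin{definition}
Let $0<\alpha\le1$. A map $f$ is $(C,\alpha)$-H\"older if $\|f(a)-f(b)\|\le C\|a-b\|^\alpha$ for all $a,b$ in its domain, and $\alpha$-H\"older if this holds for some $C$. The pair $(X,Y)$ has the $\alpha$-extension property ($\alpha$-EP) if every $\alpha$-H\"older map from a subset of $X$ into $Y$ has an $\alpha$-H\"older extension to $X$.

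It has the finite $\alpha$-EP with constant $K\ge1$ if, for all finite sets $N\subset M\subset X$, every $(C,\alpha)$-H\"older map $N\to Y$ has a $(KC,\alpha)$-H\"older extension $M\to Y$.
\end{definition}

Thus the LEP is the 1-EP. Background on Lipschitz and H\"older maps can be found in \cite{BL00}, on type and cotype in \cite{DJT95}, and on superreflexive and UMD spaces in \cite{Pis16}.

\section{Main result}

In this section we construct the two H\"older maps and then prove the main theorem. We begin with some standard facts.

Let $\sigma^i$ be the point obtained from $\sigma\in\Omega$ by changing its $i$-th sign. For $f:\Omega\to Z$ we define $\widehat f\in Z^n$ by
\begin{equation}\label{coef}
\widehat f_i=\E\,\sigma_if(\sigma)=\tfrac12\E\,\sigma_i\big(f(\sigma)-f(\sigma^i)\big).
\end{equation}
If $f$ takes values in $\ell_2$, its Walsh expansion gives the Poincar\'e inequality
\begin{equation}\label{poincare}
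\Var f:=\E\|f-\E f\|^2\le\frac14\sum_{i=1}^n\E\|f(\sigma)-f(\sigma^i)\|^2.
\end{equation}
Kahane's inequality states that $\|S_x\|_r\le\sqrt{r-1}\,\|S_x\|_2$ for $r\ge2$, in every Banach space. A real $n\times n$ matrix $A$ acts on $Z^n$ by $(Ax)_i=\sum_jA_{ij}x_j$, and $\|A\|$ denotes its norm on $\ell_2^n$.

\begin{lemma}\label{kconvex}
If $Z$ has nontrivial type, there is $\kappa\ge1$ such that for every $n\in\N$, $f:\Omega\to Z$, $x\in Z^n$ and every $n\times n$ matrix $A$,
$$\|S_{\widehat f}\|_2\le\kappa\|f\|_2\qquad\text{and}\qquad\|S_{Ax}\|_2\le\kappa\|A\|\,\|S_x\|_2.$$
\end{lemma}
\begin{proof}
The first inequality is Pisier's theorem \cite{Pis82}. The Gaussian analogue of the second one holds with constant 1, by rotation invariance and because every contraction is an average of orthogonal matrices. Since $Z$ has finite cotype, its Gaussian and Rademacher averages are equivalent \cite{MP76}.
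\end{proof}

The extension property will only be used through the following elementary lemma.

\begin{lemma}\label{approx}
Let $0<\beta\le\alpha\le1$.
\begin{enumerate}
\item[(a)] The $\alpha$-EP implies the finite $\alpha$-EP with some constant.
\item[(b)] Let $(X,Y)$ have the finite $\alpha$-EP with constant $K$. Let $M\subset X$ be finite, let $f:M\to Y$ be $(C,\beta)$-H\"older and let $\ep>0$. Then there is a $(KC\ep^{\beta-\alpha},\alpha)$-H\"older map $F:M\to Y$ with $\|F-f\|\le2KC\ep^\beta$ on $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Otherwise there are finite sets $N_k\subset M_k\subset X$ and $(1,\alpha)$-H\"older maps $f_k:N_k\to Y$ with no $(k,\alpha)$-H\"older extension to $M_k$. Fix a unit vector $u\in X$. After rescaling and translating, we may assume that $M_k\subset4ku+B_X$, $4ku\in N_k$ and $f_k(4ku)=0$. Then $\|f_k\|\le1$, and distinct sets $N_k$ are at distance at least 2. So the maps $f_k$ together define a $(2,\alpha)$-H\"older map. An $\alpha$-H\"older extension of it to $X$ gives a contradiction for large $k$.

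(b) Let $N$ be a maximal $\ep$-separated subset of $M$. The restriction of $f$ to $N$ is $(C\ep^{\beta-\alpha},\alpha)$-H\"older. Let $F$ be an extension to $M$ given by the finite $\alpha$-EP. Every $a\in M$ is within $\ep$ of some $b\in N$, and then
$$\|F(a)-f(a)\|\le\|F(a)-F(b)\|+\|f(b)-f(a)\|\le(K+1)C\ep^\beta.\qedhere$$
\end{proof}

The next two theorems replace the Mazur map. The first one may be compared with Naor's average John theorem \cite{Nao21}. That theorem applies to arbitrary measures on a normed space, with a constant depending on the dimension. Here the measure is the distribution of a Rademacher sum, and the dimension plays no role.

\begin{theorem}\label{source}
Let $X$ have nontrivial type. There is $C\ge1$ such that for every $n\in\N$ and every $x\in X^n$ with $\|S_x\|_2=1$ there is $f:\Omega\to\ell_2$ satisfying $\Var f=1$ and
\begin{equation}\label{half}
\|f(\sigma)-f(\tau)\|\le C\|S_x(\sigma)-S_x(\tau)\|^{1/2}\qquad\forall\sigma,\tau\in\Omega.
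\end{equation}
\end{theorem}

Recall from \cite[Proposition 7]{BCL94} that $Y$ has modulus of convexity of power type $r\ge2$ if and only if there is $\delta>0$ such that
\begin{equation}\label{convex}
\Big\|\frac{a+b}2\Big\|^r+\delta\|a-b\|^r\le\frac{\|a\|^r+\|b\|^r}2\qquad\forall a,b\in Y.
\end{equation}
Such a space is reflexive and has nontrivial type.

\begin{theorem}\label{target}
Let $Y$ satisfy \eqref{convex}. There is $C\ge1$ such that for every $n\in\N$ and every $\xi\in(Y^*)^n$ with $\|S_\xi\|_2=1$ there are $v\in(\ell_2)^n$ and $f:\Omega\to Y$ satisfying $\sum_i\|v_i\|^2\le C$, $\E\langle S_\xi,f\rangle\ge\frac12$ and
$$\|f(\sigma)-f(\tau)\|\le C\|S_v(\sigma)-S_v(\tau)\|^{2/r}\qquad\forall\sigma,\tau\in\Omega.$$
\end{theorem}

Both proofs use the minimax theorem in the following form. Let $\mathcal K$ and $\mathcal P$ be nonempty compact convex sets in finite dimensional spaces. Let $\Psi:\mathcal K\times\mathcal P\to\R$ be continuous, convex in the first variable and affine in the second. If for each $\pi\in\mathcal P$ there is $k\in\mathcal K$ with $\Psi(k,\pi)\le c$, then a single $k$ works for all $\pi$.

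This reduces a H\"older estimate to estimates for weighted averages. A \emph{weight} is a symmetric function $w:\Omega\times\Omega\to[0,\infty)$ vanishing on the diagonal. From now on, $\mathcal P$ is the set of weights of total mass one. We write $\Delta g(\sigma,\tau)=g(\sigma)-g(\tau)$, and sums without an index run over all ordered pairs $\sigma\ne\tau$.

Given a weight $w$, put
$$Lg(\sigma)=2^{n+1}\sum_{\tau\in\Omega}w(\sigma,\tau)\big(g(\sigma)-g(\tau)\big).$$
By the symmetry of $w$, for all $g:\Omega\to Z$ and $\phi:\Omega\to Z^*$,
\begin{equation}\label{form}
\E\langle\phi,Lg\rangle=\sum w\,\langle\Delta\phi,\Delta g\rangle.
\end{equation}
In particular, $L$ is symmetric and positive semidefinite on real functions. So we may define
$$R=(I+L)^{-1}\qquad\text{and}\qquad B=\big(\E\,\chi_i\,R\chi_j\big)_{i,j=1}^n,$$
where $\chi_i(\sigma)=\sigma_i$. The matrix $B$ is symmetric, and $\widehat{RS_x}=Bx$ for every $x\in Z^n$. Part (d) of the next proposition is a form of Ball's Markov cotype inequality \cite{Bal92}.

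\begin{prop}\label{resolvent}
For every weight $w$ the following statements hold.
\begin{enumerate}
\item[(a)] $R$ is a symmetric stochastic matrix, and $\|g-Rg\|_1\le2\sum w\|\Delta g\|$ for every $g:\Omega\to Z$.
\item[(b)] $0\le B\le I$, and for every positive semidefinite $n\times n$ matrix $Q$,
$$\tr\big((I-B)Q\big)\le\sum w(\sigma,\tau)\,\langle Q(\sigma-\tau),\sigma-\tau\rangle.$$
\item[(c)] If $\Var\phi\le\sum w|\Delta\phi|^2$ for every $\phi:\Omega\to\R$, then $B\le\frac12I$.
\item[(d)] If $Y$ satisfies \eqref{convex}, then $4\delta\sum w\|\Delta Rg\|^r\le\E\|g\|^r$ for every $g:\Omega\to Y$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) For large $t>0$ the matrix $P=I-L/t$ is symmetric and stochastic. Hence so is
$$R=\frac1{1+t}\sum_{k\ge0}\Big(\frac t{1+t}\Big)^kP^k.$$
In particular, $R$ is a contraction for each norm $\|\cdot\|_r$, $r\ge1$. Since $I-R=RL$, we get $\|g-Rg\|_1\le\|Lg\|_1\le2\sum w\|\Delta g\|$.

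(b) For $a\in\R^n$, the function $\phi=S_a$ has mean zero, $\E\phi^2=\langle a,a\rangle$ and $\E\,\phi R\phi=\langle Ba,a\rangle$. By the spectral theorem, $0\le R\le I$ and $I-R\le L$. Therefore $0\le B\le I$ and, by \eqref{form},
$$\langle(I-B)a,a\rangle\le\sum w(\sigma,\tau)\langle a,\sigma-\tau\rangle^2.$$
It remains to write $Q$ as a sum of matrices of the form $a\otimes a$.

(c) The space of functions with mean zero is invariant under $L$, and by hypothesis $L\ge I$ there. So $R\le\frac12I$ on this space, which contains every $S_a$.

(d) Let $\Phi=\|\cdot\|^r$, and for each $a\in Y$ choose a subgradient $Ja\in Y^*$ of $\Phi$ at $a$. Averaging the subgradient inequalities at $a$ and at $b$ gives
$$\Phi\Big(\frac{a+b}2\Big)\ge\frac{\Phi(a)+\Phi(b)}2-\frac14\langle Ja-Jb,a-b\rangle.$$
Thus $\langle Ja-Jb,a-b\rangle\ge4\delta\|a-b\|^r$ by \eqref{convex}. Let $f=Rg$, so that $g=f+Lf$. By \eqref{form},
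$$\E\Phi(g)\ge\E\Phi(f)+\E\langle Jf,Lf\rangle\ge\sum w\langle\Delta(Jf),\Delta f\rangle\ge4\delta\sum w\|\Delta f\|^r.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{source}]
Let $\kappa$ be the constant of $X$ in Lemma \ref{kconvex}, and put $d=\|\Delta S_x\|$. We claim that every weight satisfying the hypothesis of Proposition \ref{resolvent}(c) also satisfies
\begin{equation}\label{gap}
1\le192\kappa^6\sum wd.
\end{equation}
Indeed, let $h=S_x-RS_x$. Then $\widehat h=(I-B)x$ and $\|(I-B)^{-1}\|\le2$. The two inequalities of Lemma \ref{kconvex} give
$$1=\|S_x\|_2\le2\kappa\|S_{\widehat h}\|_2\le2\kappa^2\|h\|_2.$$
By Kahane's inequality, $\|h\|_4\le2\|S_x\|_4\le2\sqrt3$. So H\"older's inequality and Proposition \ref{resolvent}(a) yield
$$\|h\|_2^3\le\|h\|_1\|h\|_4^2\le24\sum wd,$$
and \eqref{gap} follows.

Put $C^2=200\kappa^6$ and fix $\eta>0$. Let $\mathcal K$ be the set of Gram matrices $G=(\langle f(\sigma),f(\tau)\rangle)_{\sigma,\tau}$ of maps $f:\Omega\to\ell_2$ with $\E f=0$ and $\Var f=1$. These are the positive semidefinite matrices with zero row sums and trace $2^n$, so $\mathcal K$ is compact and convex. The function
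$$\Psi(G,\pi)=\sum\pi\,\frac{\|\Delta f\|^2}{d+\eta}\qquad(G\in\mathcal K,\ \pi\in\mathcal P)$$
is affine in each variable.

Suppose that for some $\pi$ we have $\Psi(G,\pi)>C^2$ for all $G\in\mathcal K$. Considering real valued $f$, we see that the weight $w=\pi/(C^2(d+\eta))$ satisfies the hypothesis of Proposition \ref{resolvent}(c). But $\sum wd\le C^{-2}$, which contradicts \eqref{gap}.

By the minimax theorem there is $G_\eta\in\mathcal K$ such that $\Psi(G_\eta,\pi)\le C^2$ for all $\pi\in\mathcal P$. Taking $\pi$ supported on $\{(\sigma,\tau),(\tau,\sigma)\}$, we get $\|\Delta f\|^2\le C^2(d+\eta)$ at every pair, for any $f$ with Gram matrix $G_\eta$. A cluster point of $G_\eta$ as $\eta\to0$ is the Gram matrix of the required map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{target}]
Let $\kappa$ be the constant of $Y$ in Lemma \ref{kconvex}. By reflexivity there is $h:\Omega\to Y$ with $\|h\|_2=1$ and $\E\langle S_\xi,h\rangle=1$. Then $y=\widehat h$ satisfies $\|S_y\|_2\le\kappa$ and $\sum_i\langle\xi_i,y_i\rangle=1$. Consider the symmetric matrix
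$$A_{ij}=\tfrac12\big(\langle\xi_i,y_j\rangle+\langle\xi_j,y_i\rangle\big).$$
We have $\tr A=1$, and $\tr(UA)=\E\langle S_\xi,S_{Uy}\rangle$ for every symmetric matrix $U$. Taking $U=\operatorname{sign}A$ and using Lemma \ref{kconvex}, we get $\tr|A|\le\kappa^2$, where $|A|=(A^2)^{1/2}$. Define
$$Q=|A|+\tfrac1nI,\qquad v_i=Q^{1/2}e_i\in\ell_2^n,\qquad d=\|\Delta S_v\|.$$
Then $\sum_i\|v_i\|^2=\tr Q\le2\kappa^2$. Moreover, $d(\sigma,\tau)^2=\langle Q(\sigma-\tau),\sigma-\tau\rangle$, which is positive for $\sigma\ne\tau$.

Let $\mathcal K$ be the set of maps $f:\Omega\to\co S_y(\Omega)$ with $\E\langle S_\xi,f\rangle\ge\frac12$. It is compact and convex, and it contains $S_y$. The function
$$\Psi(f,\pi)=\sum\pi\,\frac{\|\Delta f\|^r}{d^2}\qquad(f\in\mathcal K,\ \pi\in\mathcal P)$$
is convex in $f$ and affine in $\pi$.

Given $\pi\in\mathcal P$, take the weight $w=\pi/(2d^2)$ and put $f=RS_y$. Since $R$ is stochastic, $f$ takes values in $\co S_y(\Omega)$. Since $\widehat f=By$, we have $\E\langle S_\xi,f\rangle=\tr(BA)$. The matrices $I-B$ and $Q-A$ are positive semidefinite, so Proposition \ref{resolvent}(b) gives
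$$1-\E\langle S_\xi,f\rangle=\tr\big((I-B)A\big)\le\tr\big((I-B)Q\big)\le\sum wd^2=\frac12.$$
Hence $f\in\mathcal K$. By Proposition \ref{resolvent}(d) and Kahane's inequality,
$$\Psi(f,\pi)=2\sum w\|\Delta RS_y\|^r\le\frac{\E\|S_y\|^r}{2\delta}\le\frac{(\kappa\sqrt r)^r}{2\delta}=:C_0.$$
The minimax theorem provides one $f\in\mathcal K$ with $\Psi(f,\pi)\le C_0$ for all $\pi\in\mathcal P$. This means that $\|\Delta f\|^r\le C_0d^2$ at every pair, and we may take $C=\max\{2\kappa^2,C_0^{1/r}\}$.
\end{proof}

We can now prove the main result. The Lipschitz case is $\alpha=1$.

\begin{theorem}\label{main}
Let $X$ and $Y$ be infinite dimensional Banach spaces, and assume that $(X,Y)$ has the $\alpha$-EP for some $0<\alpha\le1$.
\begin{enumerate}
\item[(i)] If $Y$ has nontrivial type and $\alpha>1/2$, then $X$ has type $2\alpha$.
\item[(ii)] If $Y$ is superreflexive, then $Y$ has cotype $2/\alpha$.
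\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma \ref{approx}(a), the pair $(X,Y)$ has the finite $\alpha$-EP.

(i) Since $Y$ has nontrivial type, it contains uniformly complemented copies of the spaces $\ell_2^m$ \cite{FT79,Pis82}. That is, there are operators $U_m:\ell_2^m\to Y$ and $V_m:Y\to\ell_2^m$ with $V_mU_m=I$ and $\sup_m\|U_m\|\|V_m\|<\infty$. A Hilbert-valued map on a finite set takes values in a copy of some $\ell_2^m$. We may compose it with $U_m$, extend, and then compose with $V_m$. Hence $(X,\ell_2)$ has the finite $\alpha$-EP with some constant $K$.

Put $p=2\alpha$. We claim that if $x\in X^n$ admits a map $f:\Omega\to\ell_2$ with $\Var f=1$ satisfying \eqref{half}, then
\begin{equation}\label{lower}
\Big(\sum_i\|x_i\|^p\Big)^{1/p}\ge\frac1{32K^2C^2}.
\end{equation}
By \eqref{half}, we may regard $f$ as a $(C,\frac12)$-H\"older map on the finite set $S_x(\Omega)$. Apply Lemma \ref{approx}(b) with $\ep=(4KC)^{-2}$, and compose the resulting map with $S_x$. We obtain $F:\Omega\to\ell_2$ such that
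$$\|F-f\|\le\frac12\qquad\text{and}\qquad\|\Delta F\|\le\frac14\Big(\frac{\|\Delta S_x\|}\ep\Big)^\alpha.$$
The first inequality gives $\Var F\ge\frac14$. The second one and \eqref{poincare} give
$$\Var F\le\frac1{64}\sum_i\Big(\frac{2\|x_i\|}\ep\Big)^p.$$
Therefore $(\sum_i\|x_i\|^p)^{1/p}\ge\ep/2$, which is \eqref{lower}.

Suppose that $X$ does not have nontrivial type. Then for every $n$ there is $x\in X^n$ such that
\begin{equation}\label{ell1}
\frac1{2n}\sum_i|a_i|\le\Big\|\sum_ia_ix_i\Big\|\le\frac1n\sum_i|a_i|\qquad\forall a\in\R^n,
\end{equation}
see \cite{MP76}. The map $f(\sigma)=\sigma/\sqrt n\in\ell_2^n$ has variance one. If $\sigma$ and $\tau$ differ in $k$ coordinates, then $\|\Delta f\|^2=4k/n\le4\|\Delta S_x\|$. So \eqref{half} holds with $C=2$, and \eqref{lower} gives $n^{1/p-1}\ge1/(128K^2)$. This is false for large $n$.

Thus $X$ has nontrivial type and Theorem \ref{source} applies. Consequently \eqref{lower} holds, with a fixed $C$, for every $n$ and every $x\in X^n$ with $\|S_x\|_2=1$. This says that $X$ has type $p$.

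(ii) Put $q=2/\alpha$ and $q'=q/(q-1)$. By Pisier's renorming theorem \cite{Pis75}, we may assume that $Y$ has modulus of convexity of power type $r$. This property persists when $r$ is increased, so we may assume that \eqref{convex} holds with $r\ge q$. By Dvoretzky's theorem, every finite subset of $\ell_2$ embeds into $X$ with distortion at most 2. Hence $(\ell_2,Y)$ has the finite $\alpha$-EP with some constant $K$.

Let $\xi\in(Y^*)^n$ satisfy $\|S_\xi\|_2=1$, and take $C$, $v$ and $f$ from Theorem \ref{target}. We regard $f$ as a $(C,2/r)$-H\"older map on $S_v(\Omega)$, and note that $2/r\le\alpha$. Apply Lemma \ref{approx}(b) with $\ep=(8KC)^{-r/2}$, and compose with $S_v$. We obtain $F:\Omega\to Y$ such that
$$\|F-f\|\le\frac14\qquad\text{and}\qquad\|\Delta F\|\le\frac18\Big(\frac{\|\Delta S_v\|}\ep\Big)^\alpha.$$
Since $\E\|S_\xi\|\le1$, the first inequality gives $\E\langle S_\xi,F\rangle\ge\frac14$. By \eqref{coef}, the second one gives $\|\widehat F_i\|\le\frac1{16}(2\|v_i\|/\ep)^{2/q}$. By H\"older's inequality,
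$$\frac14\le\sum_i\langle\xi_i,\widehat F_i\rangle\le\frac1{16}\Big(\frac{4C}{\ep^2}\Big)^{1/q}\Big(\sum_i\|\xi_i\|^{q'}\Big)^{1/q'}.$$
The numbers $C$ and $\ep$ depend neither on $n$ nor on $\xi$. Hence $Y^*$ has type $q'$, and therefore $Y$ has cotype $q$.
\end{proof}

\begin{remark}
The Kalton--Peck space $Z_2$ \cite{KP79} is superreflexive and has cotype $q$ for every $q>2$, but it does not have cotype 2. So $(\ell_2,Z_2)$ fails the LEP. We do not decide whether superreflexivity can be weakened to nontrivial type in (ii). Nor do we decide whether the LEP of $(X,\ell_2)$ implies Markov type 2, which is Ball's sufficient condition.
\end{remark}

For UMD spaces the conditions of Theorem \ref{main} are also sufficient, in the following sense.

\begin{corollary}\label{umd}
Let $X$ and $Y$ be infinite dimensional UMD spaces. Then $(X,Y)$ has the LEP if and only if $X$ has type 2 and $Y$ has cotype 2.

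Moreover, let $1<p\le2\le q<\infty$. Then $(X,\ell_2)$ has the $\frac p2$-EP if and only if $X$ has type $p$, and $(\ell_2,Y)$ has the $\frac2q$-EP if and only if $Y$ has cotype $q$.
\end{corollary}
\begin{proof}
UMD spaces are superreflexive, so necessity follows from Theorem \ref{main}. Sufficiency is a combination of known results, which give the $\frac pq$-EP whenever $X$ has type $p$ and $Y$ has cotype $q$.

Indeed, in UMD spaces type and cotype coincide with martingale type and cotype. By \cite{Pis75}, we may therefore assume that $X$ has modulus of smoothness of power type $p$ and that $Y$ has modulus of convexity of power type $q$. Then $X$ has Markov type $p$ \cite[Theorem 2.3]{NPSS06}. Equivalently, the metric $\|a-b\|^{p/q}$ on $X$ has Markov type $q$. Also, $Y$ has metric Markov cotype $q$ \cite[Theorem 1.5]{MN13}. Finally, Lipschitz maps from subsets of a metric space of Markov type $q$ into a dual Banach space of metric Markov cotype $q$ extend to the whole space \cite[Corollary 1.13]{MN13}.
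\end{proof}

Lipschitz maps defined on an $\eta$-separated subset of the unit ball always extend with a loss of order at most $1/\eta$ \cite{JL84}. Our last result shows that any failure of type 2 makes the loss polynomial in $1/\eta$.

\begin{corollary}\label{rate}
Let $X$ be a Banach space without type 2. There is $c>0$ with the following property. For every sufficiently small $\eta>0$ there are a finite $\eta$-separated set $N\subset B_X$ and a 1-Lipschitz map $N\to\ell_2$ with no $c\eta^{-1/2}$-Lipschitz extension to $X$.
\end{corollary}
\begin{proof}
Use Theorem \ref{source} if $X$ has nontrivial type, and the vectors \eqref{ell1} otherwise. In both cases there is $C\ge1$ such that, for every $\ep>0$, we can find $n\in\N$, $x\in X^n$ and a $(C,\frac12)$-H\"older map $f$ from $M=S_x(\Omega)$ into $\ell_2$ with
$$\|S_x\|_2\le1,\qquad\sum_i\|x_i\|^2\le\ep^2,\qquad\Var(f\circ S_x)=1.$$
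Put $D=3C^2$, $\ep=D\eta$ and $K=(8C\sqrt\ep)^{-1}$. Assume that $\eta$ is so small that $K\ge1$.

Let $W$ and $W'$ be independent copies of $S_x$, and put $\Theta=\|f(W)-f(W')\|$. Then $\E\Theta^2=2$ and $\E\Theta^4\le4C^4$. Let $H$ be the event that both $W$ and $W'$ lie in $DB_X$. Its complement has probability at most $2/D^2$. By the Cauchy--Schwarz inequality,
$$\E\,\Theta^2\mathbf 1_H\ge2-\frac{2\sqrt2\,C^2}D\ge1.$$

Let $N_0$ be a maximal $\ep$-separated subset of $M\cap DB_X$. On $N_0$ the map $f$ is $C\ep^{-1/2}$-Lipschitz. Suppose that this restriction has an extension $F:X\to\ell_2$ with Lipschitz constant $KC\ep^{-1/2}=1/(8\ep)$. As in Lemma \ref{approx}(b), we get $\|F-f\|\le\frac14$ on $M\cap DB_X$. By \eqref{poincare}, $\Var(F\circ S_x)\le\frac1{64}$. Hence
$$1\le\big(\E\,\Theta^2\mathbf 1_H\big)^{1/2}\le\big(2\Var(F\circ S_x)\big)^{1/2}+\frac12<1,$$
a contradiction. The statement follows with $N=N_0/D$ and $c=(8C\sqrt D)^{-1}$, after rescaling $f$.
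\end{proof}

\end{document}
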